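\documentclass[10pt, a4paper]{amsart}
\usepackage{amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\interior}{int}

\title[$\Omega$-Stability Without Domination]{$\Omega$-Stability Without Domination\\ for Three-Dimensional Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every closed $3$-manifold and for every $r>1$, we construct a $C^r$-open set of $\Omega$-stable vector fields whose periodic saddles carry no dominated splitting.
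Each of them has a saddle-focus whose unstable separatrix accumulates on the stable manifold, and none of them has a homoclinic orbit.
Hence the connecting lemma, the $\Omega$-stability conjecture and the weak Palis conjecture, which hold for $3$-dimensional flows in the $C^1$ topology, are false in every $C^r$ topology with $1<r\le\infty$.
The examples come from an attracting cycle of the period-doubling renormalization operator.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a vector field on a closed manifold, and let $\Omega(X)$ be its non-wandering set.
The field is \emph{$C^r$ $\Omega$-stable} if for every $C^r$-close field $Y$ there is a homeomorphism $\Omega(X)\to\Omega(Y)$ sending oriented orbits to oriented orbits.
It satisfies \emph{Axiom~A} if $\Omega(X)$ is hyperbolic and is the closure of the \emph{critical elements}, that is, of the singularities and periodic orbits.
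Axiom~A fields without cycles are $\Omega$-stable.
The $\Omega$-stability conjecture, which goes back to Palis and Smale~\cite{PS}, asserts the converse.

For $r=1$ the conjecture was proved by Palis~\cite{P1} for diffeomorphisms, following Ma\~n\'e~\cite{M}, and by Hayashi~\cite{H} for flows.
The proof has two main steps.
The first, due to Liao~\cite{L} and Ma\~n\'e, shows that robustly hyperbolic periodic orbits carry a \emph{dominated} splitting; by the criterion of Bochi and Gourmelon~\cite{BG}, domination amounts to a uniform exponential gap between singular values.
The second is the creation of homoclinic orbits.
It rests on Hayashi's \emph{connecting lemma}: if the unstable manifold of a hyperbolic critical element $\sigma$ accumulates on $W^s(\sigma)\setminus\sigma$, then a $C^1$-small perturbation produces an orbit homoclinic to $\sigma$.
Similar tools give the $C^1$ versions of two conjectures of Palis~\cite{P2} in dimension $3$.
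Every vector field is a limit of fields that are hyperbolic or have a homoclinic tangency or a singular cycle (Arroyo and Rodriguez Hertz~\cite{AR}).
It is also a limit of fields that are Morse--Smale or have a horseshoe (the \emph{weak} conjecture, proved by Gan and Yang~\cite{GY}).

Whether these theorems extend to $r>1$ is a long-standing question; see \cite{P2,B,DSS}.
Gutierrez~\cite{G} and Herman~\cite{He} found obstructions to \emph{closing} orbits in higher regularity, on a punctured torus and within a class of Hamiltonian flows, respectively.

\medskip

We show that for flows in dimension $3$ the answer is negative for every $r>1$, and that both steps of the $C^1$ proof break down.
The paper proceeds as follows.

As in Shilnikov's work~\cite{S}, the return map near a saddle-focus is close to a one-dimensional map $x\mapsto 1-\Re(c\,x^\gamma)$, where the complex number $\gamma$ is a ratio of eigenvalues.
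In Section~\ref{s.renorm} we study period doubling for these maps.
A cycle of a renormalization operator usually has unstable directions, so that infinitely renormalizable maps have positive codimension.
Here two such directions are expected.
But renormalization does not change $\gamma$, and we use these two real parameters to suppress both of them.
The outcome (Theorem~\ref{t.cycle}) is an \emph{open} set of infinitely renormalizable maps.
We borrow from Collet, Eckmann and Lanford~\cite{CEL} the idea of working near the involution $x\mapsto 1-x$, and from \cite{CEK,GST} the passage from interval maps to dissipative maps of the plane.

In Section~\ref{s.chain} we determine all the recurrence of these maps, and find that it does not depend on the map (Theorem~\ref{t.chain}).

Section~\ref{s.example} contains the main result, Theorem~\ref{t.main}.
It provides a $C^r$-open set of $\Omega$-stable vector fields without domination and without cycles, each having a singularity $\sigma$ whose unstable separatrix accumulates on $W^s(\sigma)\setminus\{\sigma\}$.
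The singularity is essential to the construction.
We do not claim that the fields are structurally stable on the whole manifold.

\section{An Attracting Cycle of Renormalization}\label{s.renorm}

Let $\gamma=\rho+i\omega$, with $0.9<\rho<1$ and $0<\omega<0.1$.
The passage near a saddle-focus is described by the continuous map $\Lambda\colon\R^2\to\C$ given by
$$
\Lambda(x,y)=x^\gamma e^{iy} \ \text{ if } x>0, \qquad \Lambda(x,y)=0 \ \text{ if } x\le 0 .
$$
Let $D=\{w\in\C;\ |w|\le 2,\ \Re w\ge-1/2\}$ and $Q=(-1.9,1.9)\times(-1,1)$.
Notice that $\Lambda$ maps $[-2,2]\times[-1,1]$ into $\interior D$.
Fix $0<\alpha\le 1/4$, and denote by $\|\cdot\|$ the $C^{1+\alpha}$ norm of maps defined on $D$.

\begin{defn}
A \emph{transition} is a $C^{1+\alpha}$ map $T=(\Phi,\Psi)\colon D\to Q$ with $T(0)=(1,0)$.
Its \emph{return map} is $h=\Lambda\circ T\colon D\to\interior D$.
\end{defn}

Every point $(d,b)$ with $d>0$ gives a symmetry of $\Lambda$:
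\begin{equation}\label{e.sym}
\Lambda\circ H=\chi\,\Lambda, \quad\text{where } H(x,y)=(dx,y+b) \text{ and } \chi=\Lambda(d,b).
\end{equation}
Taking $(d,b)=T(1)$, we define
$$
\cR_\gamma T(w)=H^{-1}\circ T\circ\Lambda\circ T(\chi w).
$$
We say that $T$ is \emph{renormalizable} if $d>0$, $\chi D\subset\interior D$, $\Phi>0$ on $\chi D$, and $\cR_\gamma T(D)\subset Q$.
This is an open condition.
When it holds, $\cR_\gamma T$ is a transition with return map $w\mapsto\chi^{-1}h^2(\chi w)$.

\begin{thm}\label{t.cycle}
There exist $\gamma_*$ and real-analytic transitions $T_0$, $T_1$, exchanged by $\cR_{\gamma_*}$, with the following property.
Given $\epsilon>0$, if $|\gamma-\gamma_*|$ and $\|T-T_0\|$ are small enough then the transition $T$ is infinitely renormalizable, and
$$
\|\cR_\gamma^nT-T_{n\bmod 2}\|<\epsilon\quad\text{for all } n\ge0 .
$$
\end{thm}

\subsection*{Proof}
We first compute $\cR_\gamma$ on a family of degenerate transitions and find the cycle in that family.
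Then we prove its stability in three steps.

Let $\cH$ be the Banach space of bounded holomorphic functions on $\{|u|<4\}$ that are real on the real axis and vanish at $0$ and $1$.
For small $\theta\in\R$, $d\in\R$ and $\eta\in\cH$, put
$$
v(u)=u+\eta(u),\quad
\ell_\theta(w)=\frac{\Re(e^{i\theta}w)}{\cos\theta},\quad
T[\theta,d,\eta]=\big(1-(1-d)\,v\circ\ell_\theta,\ 0\big).
$$
Define functions $F$, $g$ and $m$ by
\begin{gather*}
F(x)=\ell_\theta(x^\gamma)=\frac{x^\rho\cos(\omega\log x+\theta)}{\cos\theta},\qquad g=1-(1-d)\,v\circ F,\\
g\big(1-(1-d)v(u)\big)=d+u\,m(u).
\end{gather*}
The function $m$ is holomorphic on $\{|u|<1/4\}$ and depends analytically on $(\gamma,\theta,d,\eta)$.
By the chain rule, $m(0)=(1-d)^2v'(0)v'(1)F'(1)$, and
\begin{equation}\label{e.nu}
\nu:=\frac{m'(0)}{m(0)}=\frac12\left[\frac{v''(0)}{v'(0)}-(1-d)v'(0)\left(\frac{F''(1)}{F'(1)}+F'(1)\frac{v''(1)}{v'(1)}\right)\right].
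\end{equation}
Suppose that
\begin{equation}\label{e.d}
d=\exp\frac{\theta^+-\theta-\pi k}{\omega},
\end{equation}
where $k$ is a large odd integer and $\theta^+$ is small.
Then $\ell_\theta(d^\gamma w)=-s\,\ell_{\theta^+}(w)$, with $s=d^\rho\cos\theta^+/\cos\theta$.
It follows that $\cR_\gamma T[\theta,d,\eta]=T[\theta^+,d^+,\eta^+]$, where
\begin{align}
1-d^+&=\frac sd\,m(-s), \label{e.dplus}\\
\eta^+(u)&=u\left(\frac{m(-su)}{m(-s)}-1\right)=s\nu\,u(1-u)+s^2(\cdots). \label{e.etaplus}
\end{align}
The dots stand for an analytic function of $(\gamma,\theta,d,\eta,s)$.
Write
$$
\kappa=\frac{1-\rho}{\omega},\qquad U(\theta)=\log\frac{F'(1)}{\cos\theta}=\log\frac{\rho-\omega\tan\theta}{\cos\theta}.
$$
Then \eqref{e.dplus} reads $\log(1-d^+)=E$, with
\begin{equation}\label{e.E}
\begin{split}
E={}&\kappa(\pi k+\theta-\theta^+)+\log\cos\theta^++U(\theta)\\
&+\log\big(v'(0)v'(1)\big)+2\log(1-d)-s\nu+s^2(\cdots).
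\end{split}
\end{equation}
For given $\gamma$ and $k$, we use \eqref{e.d} to regard $E$ and $\eta^+$ as functions of $(\theta,\theta^+,\eta)$.

\begin{proof}[Construction of the cycle]
Fix a small $t>0$, and let
\begin{gather*}
\bar\omega=\frac{t}{1+2t^2},\qquad \bar\mu=\frac{\log(1+t^2)}2,\\
q(t)=\frac{2\log(1+2t^2)}{\log(1+t^2)}-3=1-2t^2+O(t^4).
\end{gather*}
Thus $0<q(t)<1$ and $q'(t)\ne0$.
Let $J$ be a large even integer.
Let $k_0$ be an odd integer nearest to $\pi^{-1}\bar\mu Je^{\pi J/\bar\omega}$, and let $k_1$ be an odd integer nearest to $q(t)k_0$.
(The exact value of $k_0$ only matters in Section~\ref{s.chain}.)
In the rest of this section, the symbols $O$, $o$, $\asymp$ refer to $J\to\infty$ with $t$ fixed.

The unknowns are $(\theta_0,\theta_1,\omega,\mu)$, in a small ball around $(0,\arctan t,\bar\omega,\bar\mu)$.
We define $\rho$ by $\kappa=\mu/(\pi k_0)$.
Reading indices mod~$2$, let $d_n$ and $s_n$ correspond to $(\theta,\theta^+,k)=(\theta_n,\theta_{n+1},k_n)$.
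Then
$$
s_n\asymp d_n,\qquad d_0=o(d_1),\qquad d_1=O(\kappa^N)\ \text{ for every } N.
$$
By \eqref{e.etaplus}, the two maps $\eta\mapsto\eta^+$ contract a small ball of $\cH$.
So there is a unique pair $\eta_0$, $\eta_1$ in that ball with $\eta_n^+=\eta_{n+1}$.
It depends continuously on the unknowns, and $\eta_{n+1}=O(d_n)$.
The transitions $T_n=T[\theta_n,d_n,\eta_n]$ form a cycle provided that
\begin{equation}\label{e.cycle}
\log(1-d_{n+1})=E(\theta_n,\theta_{n+1},\eta_n),\qquad n=0,1.
\end{equation}

Two more equations come from the derivative.
A vector tangent to our family at $T_n$ is a triple $(\dot\theta_n,\dot\theta_{n+1},\dot\eta_n)$; the indices of dotted quantities are not reduced mod~$2$.
Put $c_n=d_n/(\omega(1-d_n))$.
Along a cycle, tangent vectors evolve by
\begin{equation}\label{e.linear}
\begin{aligned}
-c_{n+1}\dot\theta_{n+2}&=A_n\dot\theta_n+B_n\dot\theta_{n+1}+C_n\dot\eta_n,\\
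\dot\eta_{n+1}&=A'_n\dot\theta_n+B'_n\dot\theta_{n+1}+C'_n\dot\eta_n .
\end{aligned}
\end{equation}
Here $A_n$, $B_n+c_{n+1}$, $C_n$ are the partial derivatives of $E$ at $(\theta_n,\theta_{n+1},\eta_n)$, and $A_n'$, $B_n'$, $C_n'$ are those of $\eta^+$.
The latter are $O(d_n)$, while
$$
A_n=U'(\theta_n)+\kappa+O(d_1),\quad B_n=-\tan\theta_{n+1}-\kappa+O(d_1),\quad C_n=O(1).
$$
In particular $B_0$ is bounded away from zero.
We require that
\begin{equation}\label{e.tuning}
A_1=\frac{c_0\,C_0A_1'}{B_0},\qquad B_1=\frac{c_0\,(A_0+C_0B_1')}{B_0}.
\end{equation}

Let $\bar U$ denote the function $U$ with $\rho=1$.
Up to continuous error terms that are uniformly $O(\kappa)$, equations \eqref{e.cycle} and \eqref{e.tuning} are
\begin{gather*}
\mu+\log\cos\theta_1+\bar U(\theta_0)=0,\qquad q(t)\mu+\log\cos\theta_0+\bar U(\theta_1)=0,\\
\bar U'(\theta_1)=0,\qquad \tan\theta_0=0 .
\end{gather*}
Put $t_1=\tan\theta_1$.
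The fourth, third and first equations give in turn $\theta_0=0$, $\omega=t_1/(1+2t_1^2)$ and $\mu=\frac12\log(1+t_1^2)$, each as a simple root.
The second one then becomes $\mu\,(q(t)-q(t_1))=0$.
So the center of the ball is a non-degenerate solution of this system.
By Brouwer's theorem, for large $J$ the exact equations have a solution at distance $O(\kappa)$ from the center.
It defines $\gamma_*$, $T_0$ and $T_1$.
For later use, note that \eqref{e.tuning} and the choice of $k_0$ give
\begin{equation}\label{e.record}
\tan\theta_0=-\kappa+O(d_1),\qquad \kappa Je^{\pi J/\omega}\to1 .
\end{equation}
The construction is complete.
\end{proof}

\begin{lemma}\label{l.tangent}
If $J$ is large then every solution of \eqref{e.linear} is bounded by a constant multiple of $2^{-n}$.
\end{lemma}

\begin{proof}
We begin by showing that the functional $C_1$ takes the value $o(d_1)$ on the function $u(1-u)$.
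Differentiate \eqref{e.E} in that direction.
The term $\log(v'(0)v'(1))$ contributes $1/v'(0)-1/v'(1)$, which is $O(d_0)$ because $\eta_1=O(d_0)$.
The last term contributes $O(d_1^2)$.
As for the term $s\nu$, we have $F'(1)\to1-\bar\omega t$ and $F''(1)\to-\bar\omega(\bar\omega+t)$.
By \eqref{e.nu}, the derivative of $2\nu$ tends to
$$
-2+\frac{\bar\omega(\bar\omega+t)}{1-\bar\omega t}+2(1-\bar\omega t),
$$
which vanishes by the definition of $\bar\omega$.
This proves the assertion.

Let $n$ be even, and put $z_n=|\dot\theta_n|+|\dot\theta_{n+1}|+\|\dot\eta_n\|_{\cH}$.
By \eqref{e.etaplus},
$$
\dot\eta_{n+1}=O(d_0z_n)\,u(1-u)+O(d_0^2z_n),
$$
where the first coefficient is a scalar.
Hence $C_1\dot\eta_{n+1}=o(d_0d_1)z_n$.
Now combine the equations \eqref{e.linear} of indices $n+1$ and $n+2$.
By \eqref{e.tuning} the terms in $\dot\theta_{n+1}$ and $\dot\theta_{n+2}$ cancel, and we are left with
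$$
c_0c_1\dot\theta_{n+4}=(B_0C_1-c_0C_0C_1')\,\dot\eta_{n+1}=o(d_0d_1)z_n .
$$
So $\dot\theta_{n+4}=o(1)z_n$.
Moreover,
$$
\dot\eta_{n+2}=O(d_1)\big(z_n+|\dot\theta_{n+2}|\big),\qquad
-B_0\dot\theta_{n+3}=c_1\dot\theta_{n+4}+A_0\dot\theta_{n+2}+C_0\dot\eta_{n+2}.
$$
Therefore $z_{n+2}\le O(1)|\dot\theta_{n+2}|+o(1)z_n$.
Using this with $n+2$ in place of $n$, we get $z_{n+4}\le o(1)(z_n+z_{n+2})$, and the lemma follows.
\end{proof}

Consider now the space of all $C^{1+\alpha}$ maps $P\colon D\to\R^2$ with $P(0)=0$.
Let $L_nP$ be the pointwise derivative of $\cR_{\gamma_*}$ at $T_n$ in the direction $P$.
The operators $L_n$ are bounded for the $C^1$ norm and for the $C^{1+\alpha}$ norm.

\begin{lemma}\label{l.linear}
If $J$ is large then there is $K$ such that $\|L_{n-1}\cdots L_0\|\le K2^{-n}$ for all $n$.
\end{lemma}

\begin{proof}
We claim that $L_n=L_n'+L_n''$, where $L_n'$ is bounded, has finite rank and takes values tangent to the family $T[\theta,d,\eta]$, and $\|L_n''\|=O(d_1^\alpha)$.

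Subtracting from $P$ a multiple of the tangent vector $\partial_dT=(v\circ\ell_\theta,0)$, whose image under $L_n$ is tangent, we can assume that $P(1)=(0,\dot b)$.
Then $d$ does not vary to first order, and $\dot\chi=i\dot b\chi$.
Let $S=T_n\circ\Lambda\circ T_n$, and let $\dot S$ be its variation.
On the disc $\{|w|\le1/10\}$, the map
$$
(W_1,W_2)(w)=\dot S(w)+DS(w)\cdot(i\dot bw)-(0,\dot b)
$$
has $C^{1+\alpha}$ norm $O(\|P\|)$ and vanishes at $0$.
We have
$$
L_nP(w)=\big(d_n^{-1}W_1(\chi w),\ W_2(\chi w)\big).
$$
Since $|\chi|\asymp d_n$, this differs by $O(d_n^\alpha\|P\|)$ from $(\ell,0)$, where $\ell$ is a real linear form of norm $O(\|P\|)$.
At $T_{n+1}$, the tangent vectors $\partial_dT$ and $\partial_\theta T$ are $O(d_1)$-close to $(\ell_{\theta_{n+1}},0)$ and $(\Im w/\cos^2\theta_{n+1},0)$.
So $(\ell,0)$ is $O(d_1\|P\|)$-close to a linear combination of them.
This proves the claim.

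Take $J$ so large that $\|L''_n\|\le1/4$, and write
$$
L_{n-1}\cdots L_0=L''_{n-1}\cdots L''_0+\sum_{j<n}(L_{n-1}\cdots L_{j+1}L_j')\,L''_{j-1}\cdots L''_0 .
$$
By Lemma~\ref{l.tangent}, the operator in parentheses has norm at most a constant times $2^{j-n}$.
Summing over $j$ gives the result.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t.cycle}]
The operator $\cR_\gamma$ is not differentiable on $C^{1+\alpha}$, so we treat the $\alpha$-H\"older seminorm $[P]$ of $DP$ separately.
Write $\cR_\gamma(T_n+P)=T_{n+1}+P^+$ and $\delta=|\gamma-\gamma_*|$.
We claim that if $J$ is large and $\|P\|$, $\delta$ are small then
\begin{align}
\|P^+-L_nP\|_{C^1}&\le K\big(\|P\|^{1+\alpha}+\delta\big), \label{e.C1}\\
[P^+]&\le\tfrac14[P]+K\big(\|P\|_{C^1}+\delta\big), \label{e.holder}
\end{align}
where $K$ may depend on $J$.

All maps in the definition of $P^+$, except $P$ itself, are smooth where they are used.
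So \eqref{e.C1} is Taylor's formula; the exponent $1+\alpha$ arises because $DP$ is evaluated at points displaced by at most $K(\|P\|+\delta)$.
For \eqref{e.holder}, note that on $\{|w|\le 1/10\}$ the map $T\circ\Lambda\circ T$ differs from $S$ by $O(\|P\|+\delta)$ in the $C^{1+\alpha}$ norm, uniformly in $J$.
Rescaling by $H$ and $\chi$ multiplies the seminorm of this difference by $O(|\chi|^{1+\alpha}/d_n)=O(d_n^\alpha)$.
The change in $H$ and $\chi$ affects the rescaling of the smooth map $S$ by at most $K(\|P\|_{C^0}+\delta)$.
This proves the claim.

Fix such a $J$, and let $P_j=\cR_\gamma^jT-T_j$.
For any given $N$, inequality \eqref{e.C1} and Lemma~\ref{l.linear} yield
$$
\|P_j\|_{C^1}\le K2^{-j}\|P_0\|+K_N\big(\|P_0\|^{1+\alpha}+\delta\big),\qquad j\le N,
$$
provided $\|P_0\|$ and $\delta$ are small.
Then \eqref{e.holder} gives
$$
\|P_N\|\le K'2^{-N}\|P_0\|+K'_N\big(\|P_0\|^{1+\alpha}+\delta\big),
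$$
with $K'$ independent of $N$.
Choose an even $N$ with $K'2^{-N}<1/2$.
Then $\cR_\gamma^N$ maps any sufficiently small ball around $T_0$ into itself, as soon as $\delta$ is small compared with the radius.
The theorem follows.
\end{proof}

\section{Chain Recurrent Sets}\label{s.chain}

Denote by $Z(h)$ the chain recurrent set of a continuous map $h$ of a compact metric space.
We use the following standard facts; see e.g.~\cite{BC}.
The set $Z(h)$ depends upper semicontinuously on $h$, and
$$
Z(h)=Z(h^2)=h(Z(h))=Z\big(h|Z(h)\big).
$$
Call a closed set $B$ \emph{trapping} if $h(B)\subset\interior B$.
In that case $Z(h)\cap B=Z(h|B)$, and a chain recurrent point whose image is in $B$ belongs to $\interior B$.

\begin{thm}\label{t.chain}
The cycle of Theorem~\ref{t.cycle} can be chosen so that the following holds.
Let $(\gamma,T)$ be close to $(\gamma_*,T_0)$, with $T=(\Phi,\Psi)$ injective, and let $h$ be the return map. Then:
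\begin{itemize}
\item[(a)] $Z(h)$ consists of a Cantor set $Z_\infty\ni0$, on which $h$ is conjugate to the dyadic adding machine, and of countably many hyperbolic periodic points.
The saddles among them accumulate on every point of $Z_\infty$.
\item[(b)] $\Phi$ vanishes at the preimage of $0$ in $Z_\infty$, and is positive on the rest of $Z(h)$.
\item[(c)] For any two such pairs $(\gamma,T)$, the maps $h|Z(h)$ are conjugate by a homeomorphism that fixes $0$.
\end{itemize}
\end{thm}

\subsection*{Proof}
We start with the interval maps of the cycle itself.

\begin{lemma}\label{l.interval}
Take $t$ small and then $J$ large.
Let $n\in\{0,1\}$, let $g$ and $d$ be associated to $T_n$, and let $G=g\circ g$.
Then $g$ has a fixed point $p$ near $1/2$ such that $g>p$ on $[0,p)$, $g<p$ on $(p,2]$, and $G'(p)>1$.
The set
$$
\{x\in[2d,p);\ G(x)\ge x\}
$$
is a finite disjoint union of intervals $[x^-,x^+]\subset(3d,p)$.
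On each of them $G'>0$, $G(x)>x$ in the interior, and $G'(x^-)>1>G'(x^+)$.
\end{lemma}

\begin{proof}
We write $\theta=\theta_n$.
Since $J$ is chosen after $t$, quantities that tend to $0$ as $J\to\infty$ are negligible compared with any power of $\omega$.

\emph{The region $x\ge e^{-10}$.}
The map $g$ is uniformly close to $1-x$ on $[0,2]$.
We have $\tan\theta=n\omega+O(\omega^3)$.
Hence, in the $C^1$ norm on compact subsets of $(0,2]$ and $(0,1)$ respectively,
$$
F(x)=x-\omega^2\varphi(x)+O(\omega^4),\qquad G(x)=x+\omega^2\Delta(x)+O(\omega^4),
$$
where $\varphi(x)=x(\frac12\log^2x+n\log x)$ and $\Delta(x)=\varphi(1-x)-\varphi(x)$.
With $\beta=n+1$,
$$
-2\Delta'(x)=(\log x+\beta)^2+(\log(1-x)+\beta)^2-2\beta .
$$
This function is decreasing on $(0,e^{-\beta}]$.
It is negative on $[e^{-\beta},1/2]$: if $\beta=1$ both squares are less than $1$, and if $\beta=2$ we use that $0\le\log y+2<2\sqrt y$ for $e^{-2}\le y<1$.
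Since $\Delta(0^+)=\Delta(1/2)=0$, we get $\Delta<0$ on $(0,1/2)$ and $\Delta'(1/2)>0$.
This gives the assertions about $p$, and shows that $G(x)<x$ on $[e^{-10},p)$.

\emph{The region $2d\le x\le e^{-10}$.}
Here $|F(x)|\le2x$ and $G=d+F\cdot(m\circ F)$.
In the variable $\vartheta=\omega\log x+\theta$,
$$
\Gamma:=\frac{G(x)}x=a\cos\vartheta+\frac dx,\qquad\text{where } a=\frac{m(F(x))\,x^{\rho-1}}{\cos\theta}.
$$
We have
\begin{equation}\label{e.m}
m(u)=\frac{F(1)-F(1-u)}{u}+O(d_1),
\end{equation}
so $|m-1|\le2\omega^2$ and $|m'|,|m''|\le1/2$ for $|u|\le2e^{-10}$.
Also $1\le x^{\rho-1}\le1+\omega^2$, because $\pi k_n\kappa\le\mu=\omega^2/2+O(\omega^4)$.
Thus $|a-1|\le5\omega^2$.

If $x\ge e^{-\pi/\omega}$ then $\cos\vartheta\le\cos8\omega$ and $d/x$ is negligible, so $\Gamma<1$.
If $x\le de^{1/\omega}$ then $\cos\vartheta<0$ by \eqref{e.d}, so $\Gamma<1/2$.
In the remaining range, the functions $F(x)$ and $d/x$ and their first two derivatives in $\vartheta$ are $O(\omega^{-2}e^{-1/\omega})$.
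So there $\Gamma$ is $O(\omega^2)$-close to $\cos\vartheta$ in the $C^2$ norm.
Consequently $\Gamma<1$ outside the \emph{windows} $\{\operatorname{dist}(\vartheta,2\pi\Z)\le1/2\}$.
A window that meets the range is contained in it.
On each window $\Gamma$ is a strictly concave function of $\vartheta$, and $G'=\Gamma+\omega\,\partial_\vartheta\Gamma>0$.
The lemma is thereby reduced to:

\begin{claim}
On each window, the maximum of $\Gamma$ is different from $1$.
\end{claim}

First let $n=0$.
The function $F$ is concave near $1$, and $F'(1)=1+O(d_1)$ by \eqref{e.record}.
So \eqref{e.m} gives $m(u)\ge1-O(d_1)$ for $0<u\le 2e^{-10}$.
Since $x^{\rho-1}\ge e^{\pi\kappa}$, we have $\Gamma>1$ at the center of every window.

Now let $n=1$.
The windows are centered at $\vartheta=\pi(j-k_1)$, with $j$ odd and $0<j<k_1$.
On the $j$-th one, $|\omega\log(x/d)-\pi j|\le1$.
By \eqref{e.dplus},
$$
a=\frac{1-d_0}{\cos\theta_0}\cdot e^{-\kappa\omega\log(x/d)}\cdot\frac{m(F(x))}{m(-s_1)} .
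$$
The first factor is $1+O(\kappa^2)$.
The logarithm of the last one has modulus at most $4x$, which is less than $\kappa j/2$.
Indeed, if $j\le k_1/2$ then $x$ is exponentially small in $1/\kappa$; otherwise $\kappa j\ge\omega^2/20$, while $x\le e^{-\pi/\omega}$.
Hence $-\log a$ lies between $(\pi-2)\kappa j$ and $(\pi+2)\kappa j$.
As $\kappa j$ is small,
$$
1-6\kappa j\le a\le1-\kappa j .
$$
Recall that $J$ is even and that $\kappa Je^{\pi J/\omega}\to1$.
If $j\le J-1$ then, at the center of the window,
$$
\Gamma\ge1-6\kappa J+e^{2/\omega}e^{-\pi J/\omega}>1 .
$$
If $j\ge J+1$ then, on the whole window,
$$
\Gamma\le1-\kappa J+e^{-2/\omega}e^{-\pi J/\omega}<1 .
$$
This proves the claim, and the lemma.
\end{proof}

From now on $t$ and $J$ are fixed.
For a renormalizable transition, define two maps from $D$ to itself by
$$
\iota_0(w)=\chi w,\qquad \iota_1(w)=h(\chi w).
$$

\begin{lemma}\label{l.step}
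Let $(\gamma,T)$ be close to $(\gamma_*,T_n)$, and let $h$, $h^+$ be the return maps of $T$, $\cR_\gamma T$.
Then
$$
Z(h)=\Pi\sqcup\iota_0\big(Z(h^+)\big)\sqcup\iota_1\big(Z(h^+)\big).
$$
Here $\Pi$ is the continuation of a fixed finite set of hyperbolic periodic orbits, one of which is a saddle, and $\Phi>0$ on $\Pi$.
\end{lemma}

\begin{proof}
Suppose first that $(\gamma,T)=(\gamma_*,T_n)$.
Then $h(D)$ is contained in the arc $\{x^\gamma;\ 0\le x\le2\}$, on which $h$ acts as $\hat g=\max(g,0)$.
By renormalizability, $[0,2d]$ is trapping for $\hat g^2$.

Let $x\in(2d,p)$.
If $G(x)<x$ then $[0,x]$ is trapping for $\hat g^2$, by Lemma~\ref{l.interval}.
If $x\in(x^-,x^+)$ then $[x,x^++\epsilon]$ is trapping for small $\epsilon$.
In both cases $x$ is not chain recurrent.
Moreover, a chain recurrent point larger than $p$ is the image of one smaller than $p$.
So every chain recurrent point $x$ either belongs to the orbit of $p$ or of some $x^\pm$, or satisfies $\min(x,\hat g(x))\le2d$.

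Let $\Pi\subset D$ correspond to the first alternative.
The multipliers of these orbits are $0$ and their multiplier under $g$.
So they are hyperbolic, and $p$ gives a saddle.
The set $\Pi$ is disjoint from $\chi D\cup h^{-1}(\chi D)$, whereas $Z(h)\setminus\Pi$ is a compact subset of the forward invariant open set
$$
O=\interior(\chi D)\cup h^{-1}\big(\interior(\chi D)\big).
$$

Now perturb $(\gamma,T)$.
By upper semicontinuity, $Z(h)\setminus O$ lies in a small neighborhood of $\Pi$, and each of its points has a full orbit in that neighborhood.
By hyperbolicity, it is the continuation of $\Pi$.
Finally, $\chi D$ is trapping for $h^2$.
Therefore $Z(h)\cap\chi D=\iota_0(Z(h^+))$, and the rest of $Z(h)\cap O$ is the image of this set under $h$.
The union is disjoint because $\iota_0(D)$ is near $0$ and $\iota_1(D)$ is near $1$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t.chain}]
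By Theorem~\ref{t.cycle}, Lemma~\ref{l.step} applies to every $\cR_\gamma^nT$.
Denote the corresponding objects by $h_n$, $\Pi_n$, $\iota_{n,0}$, $\iota_{n,1}$.
Since $\Lambda$ is injective near $(1,0)$, all the maps $\cR_\gamma^nT$ and $\iota_{n,j}$ are injective, by induction.
Since $|\chi|$ is small, the $\iota_{n,j}$ are uniform contractions.

Iterating Lemma~\ref{l.step}, we see that each point of $Z(h)$ has a unique \emph{address}.
This is either a word $j_0\cdots j_{n-1}$ together with a point $w\in\Pi_n$, standing for $\iota_{0,j_0}\circ\cdots\circ\iota_{n-1,j_{n-1}}(w)$, or an infinite word.
Each address represents exactly one point.
Points with finite address are isolated, and at the other points the cylinders form a basis of neighborhoods.
The identities
$$
h_n\circ\iota_{n,0}=\iota_{n,1},\qquad h_n\circ\iota_{n,1}=\iota_{n,0}\circ h_{n+1}
$$
show that $h$ adds $1$ to the word, with carry; if the carry leaves a word of length $n$, then $w$ is replaced by $h_n(w)$.

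This description does not depend on $(\gamma,T)$, and the point $0$ has address $000\cdots$.
Properties (a) and (c) follow.
The only point of $Z(h)$ sent to $0$ is $111\cdots$.
So $\Phi$ is positive at all other points and is $\le0$ at this one.
As this point is not isolated, $\Phi$ vanishes there, and (b) holds.
\end{proof}

\section{The Example}\label{s.example}

A \emph{cycle} of a vector field is a finite sequence of critical elements, each joined to the next, and the last to the first, by a non-critical orbit.
A homoclinic orbit is a cycle of length one.
The \emph{linear Poincar\'e flow} of $Y$ is the cocycle induced by the derivative of the flow on the bundle $TM/\R Y$ over the regular points.
For non-integer $r$, the symbol $C^r$ refers to the H\"older topology.

\begin{thm}\label{t.main}
Let $M$ be a closed $3$-manifold and let $1<r\le\infty$.
There are a $C^\infty$ vector field $X$ on $M$ and a $C^r$-neighborhood $\cU$ of $X$ such that every $Y\in\cU$ has the following properties:
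\begin{itemize}
\item[(a)] There is a saddle-focus $\sigma$ with an unstable separatrix that accumulates on $W^s(\sigma)\setminus\{\sigma\}$.
The closure $\Sigma$ of this separatrix is homeomorphic to the dyadic solenoid, and $\Omega(Y)$ is the union of $\Sigma$ and the critical elements.
\item[(b)] There is a homeomorphism $\Omega(X)\to\Omega(Y)$ sending oriented orbits to oriented orbits.
\item[(c)] All critical elements are hyperbolic, and there are no cycles.
\item[(d)] The periodic saddles accumulate on $\Sigma$, and the linear Poincar\'e flow has no dominated splitting over their union.
\end{itemize}
\end{thm}

By (d), no field in $\cU$ satisfies Axiom~A, so none is Morse--Smale.
By (c), none has a homoclinic orbit, a horseshoe or a singular cycle.
Together with (a) and (b), this gives:

\begin{cor}
For vector fields on any closed $3$-manifold and any $1<r\le\infty$, the following are false in the $C^r$ topology:
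the connecting lemma, the $\Omega$-stability conjecture, the weak Palis conjecture, and the density of fields that are hyperbolic or have a homoclinic tangency or a singular cycle.
\end{cor}

\begin{rem}
The field obtained for $r=2$ serves for all $r\ge2$.
Since $\cU$ is open, it can be taken real-analytic.
\end{rem}

\subsection*{Proof}
We can assume that $r\le2$.
We apply Theorems~\ref{t.cycle} and~\ref{t.chain} with $\alpha=(r-1)/4$.

Differentiable linearization of saddle-foci is due to Hartman and, in H\"older classes, to Newhouse; see~\cite{N}.
We need the linearizing chart to be close to the identity, so we include a proof.
Let $X_\gamma$ be the field $\dot w=-\gamma w$, $\dot z=z$ on $\C\times\R$.

\begin{lemma}\label{l.lin}
Let $Y$ be $C^r$-close to $X_{\gamma_*}$ on the ball of radius $2$.
Then there is a chart, $C^{1+\alpha}$-close to the identity on the ball of radius $3/2$, in which $Y$ is a constant multiple of $X_\gamma$, with $\gamma$ close to $\gamma_*$.
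\end{lemma}

\begin{proof}
After an affine change of coordinates, a rescaling of time and a cut-off, $Y-X_\gamma$ has compact support, has small $C^r$ norm $\epsilon$, and vanishes at $0$ with its derivative.
Let $f$ be the time-one map and let $\lambda=e^{-\gamma}$.
The stable manifold $W^s$ is a graph over the $w$-plane.
In the coordinate $w$, the map $f|W^s$ is a contraction $f_s$ which is $C^r$-close to $Df_s(0)=\lambda$.
On bounded sets, consecutive terms of the sequence $\lambda^{-j}f_s^j$ differ in the $C^r$ norm by $O\big(\epsilon|\lambda|^{-j}(|\lambda|+O(\epsilon))^{rj}\big)$.
So the sequence converges to a function $u_0(w)$ that is $C^r$-close to $w$ and satisfies $u_0\circ f_s=\lambda u_0$.

Regard $u_0$ as a function of $(w,z)$.
Let $\psi$ be the product of $u_0\circ f-\lambda u_0$ by a cut-off function equal to $1$ on a large ball.
It is $C^r$-small and vanishes on $W^s$.
Since $f^{-1}$ contracts the vertical distance to $W^s$, on bounded sets we have
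$$
\|\psi\circ f^{-j}\|_{C^0}=O(\epsilon)\,e^{(-1+O(\epsilon))j},\qquad
\|\psi\circ f^{-j}\|_{C^r}=O(\epsilon)\,e^{(r\rho+O(\epsilon))j}.
$$
Interpolating, we get
$$
|\lambda|^j\,\|\psi\circ f^{-j}\|_{C^{1+\alpha}}=O(\epsilon)\,e^{(\alpha\rho-3\alpha/r+O(\epsilon))j},
$$
which is summable.
So the function $u=u_0-\sum_{j\ge1}\lambda^{j-1}\psi\circ f^{-j}$ is $C^{1+\alpha}$-close to $w$, and $u\circ f=\lambda u$ on the large ball.
If $Y^\tau$ denotes the flow, then $\int_0^1e^{\gamma\tau}u\circ Y^\tau\,d\tau$ is the first coordinate of the required chart.
The second coordinate is obtained in the same way from $f^{-1}$.
The exponent to be checked is then $\alpha-3\alpha\rho/r$, which is negative as well.
\end{proof}

We use two cross-sections of $X_\gamma$.
We identify $(x,y)\in Q$ with the point $(e^{iy},x/10)$, and we identify a number $w$ in a neighborhood of $D$ with the point $(10^{-\gamma}w,1)$.
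For $x>0$, the flow carries $(x,y)$ to $\Lambda(x,y)\in\interior D$.
The points with $x=0$ lie on the stable manifold of the origin.

\begin{proof}[Construction of $X$]
On the solid torus $V=\{|w|\le R\}\times\R/12\Z$, consider the field
$$
\dot w=-\gamma_*w,\qquad \dot z=\xi(w,z).
$$
We choose the smooth function $\xi$ equal to $1$ for $|w|\ge4$ and on the slab $4\le z\le8$.
For $|w|\le3$ we let it depend on $z$ only, be equal to $z$ on $[-2,2]$, and have just one other zero, a simple one at $z=-3$.
The field points inwards along $\partial V$.
Its singularities are the saddle-focus $\sigma=(0,0)$ and the sink $(0,-3)$.
The section $D$ flows forwards to the disc $\{z=4\}$.
If $R$ is large, the section $Q$ flows backwards onto an open disc $Q'\subset\{z=-4\}=\{z=8\}$.

Write $T_0=(\Phi_0,0)$, and let $T_X=(\Phi_0,\pm\epsilon\Im w)$ with $\epsilon>0$ small.
This is a transition close to $T_0$, and it embeds a neighborhood of $D$ into $Q$.
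Any two orientation-preserving embeddings of a closed disc in an open disc differ by a compactly supported isotopy.
So, for the appropriate sign, we can modify $\dot w$ in the interior of the slab in such a way that the whole disc $\{z=4\}$ is carried into $Q'$, and the resulting map from a neighborhood of $D$ to $Q$ is $T_X$.

Finally, take a Morse--Smale field on $M$ with an attracting periodic orbit inside a ball.
Replace a trapping solid torus around that orbit by $V$, interpolating in a collar between the two inward-pointing fields.
This defines $X$.
Outside $V$, the chain recurrent set of $X$ consists of finitely many hyperbolic critical elements.
For nearby fields it consists of their continuations.
So only the orbits contained in $V$ remain to be studied.
\end{proof}

Let $Y$ be $C^r$-close to $X$.
Define the two sections in the chart of Lemma~\ref{l.lin}.
The flow of $Y$ induces a map from a neighborhood of $D$ to $Q$ that is $C^{1+\alpha}$-close to $T_X$.
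We reparametrize the sections by a symmetry \eqref{e.sym} close to the identity, so that this map sends $0$ to $(1,0)$.
It becomes an injective transition $T=(\Phi,\Psi)$, to which Theorem~\ref{t.chain} applies.
Let $h$ be its return map.

An orbit that crosses $\{z=4\}$ goes on to meet $Q$ at some point $(x,y)$.
If $x<0$ it converges to the sink.
If $x=0$ it converges to $\sigma$.
If $x>0$ it meets $D$ at $\Lambda(x,y)$, and then crosses $\{z=4\}$ again.
In particular, $h$ is the first return map on the set $\{\Phi>0\}$, and the other points of $D$ never return.

\begin{claim}
Every orbit contained in $V$ is equal to $\sigma$, or converges to the sink, or meets $\interior D$.
\end{claim}

\begin{proof}
An orbit that does not cross $\{z=4\}$ avoids the slab.
For $X$, such orbits fill the segment joining the sink to $\sigma$.
For $Y$ they lie near that segment.
Those which are not in the basin of the sink stay near $\sigma$, and hence are equal to $\sigma$.
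By the same argument, an orbit that crosses $\{z=4\}$ exactly once has $\sigma$ as its $\alpha$-limit set; so it is the separatrix through $0\in D$.
An orbit that crosses twice meets $\interior D$ in between.
\end{proof}

\begin{proof}[Proof of (a) and (b)]
A point of $\Omega(Y)\cap\interior D$ is non-wandering for $h$, so it belongs to $Z(h)$.
Conversely, the periodic points are dense in $Z(h)$, and they lie on periodic orbits of $Y$.
By the claim, $\Omega(Y)\cap V$ consists of the sink and of the set $\Omega'$ formed by $\sigma$ and the orbits through $Z(h)$.

To each $w\in Z(h)$ we attach a path from $w$ to $h(w)$.
On $[0,1/2]$ it follows the orbit from $w$ to $T(w)$, with parameter proportional to time.
On $[1/2,1]$ it follows the orbit from $T(w)$ to $h(w)$, with parameter an affine function of $z-|w|$ in the linearizing chart.
There is exactly one point of $Z(h)$ where $\Phi=0$.
For that point, the second half of the path is the broken orbit that reaches $\sigma$ along $W^s(\sigma)$, at parameter $3/4$, and leaves it along the separatrix through $0$.
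These paths depend continuously on the point, as one sees from the linear flow.
They define a continuous bijection, hence a homeomorphism, from the mapping torus of $h|Z(h)$ onto $\Omega'$.

Property (b) now follows from Theorem~\ref{t.chain}(c).
The forward orbit of $0$ is dense in $Z_\infty$.
So the closure $\Sigma$ of the separatrix is the mapping torus of the adding machine, and it contains a regular orbit of $W^s(\sigma)$.
This proves (a).
\end{proof}

\begin{proof}[Proof of (c)]
The critical elements are hyperbolic by Theorem~\ref{t.chain}(a).
A cycle would be contained in $V$, and would not involve the sink.
By the claim, its connecting orbits would meet $D$, necessarily at chain recurrent points of $h$.
These orbits would therefore lie in $\Sigma$.
But each regular orbit of $\Sigma$ has a half-orbit that is dense in $\Sigma$, so it cannot join two critical elements.
\end{proof}

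\begin{proof}[Proof of (d)]
The saddles accumulate on $\Sigma$ by Theorem~\ref{t.chain}(a).
Suppose that there is a dominated splitting over their union.
Then, as in the easy implication of the criterion of~\cite{BG}, the ratio between the two singular values of the linear Poincar\'e flow at time $\tau\ge0$ is at least $K^{-1}e^{c\tau}$, for uniform constants $K$, $c>0$.
By continuity the same bound holds along the separatrix.
Fix $\tau$, and let the base point tend to $\sigma$ along the local unstable manifold.
The linear Poincar\'e map converges to the map induced by $DY^\tau(\sigma)$ on the quotient of $T_\sigma M$ by the unstable line.
Since $\sigma$ is a saddle-focus, this map is conformal for an inner product that does not depend on $\tau$.
For large $\tau$ we obtain a contradiction.
\end{proof}

The proof of Theorem~\ref{t.main} is complete.

\end{document}
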